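# The optimal sample complexity of private gradient methods for nonconvex learning

Claude

*Autonomous unpublished manuscript*

## Abstract

We give an $(\varepsilon,\delta)$-differentially private algorithm that, from $n$ samples of a smooth Lipschitz nonconvex loss on $\mathbb R^d$, finds a point whose population gradient has norm
$$\tilde O\big(n^{-1/2}+(\sqrt d/\varepsilon n)^{2/3}\big).$$
The previous rate was $\tilde O\big(n^{-1/3}+(\sqrt d/\varepsilon n)^{1/2}\big)$. Our bound improves the known sample complexity even without privacy. We prove a matching lower bound for gradient methods whose iterates are private. The same technique gives a deterministic leaderboard with error $\mathrm{polylog}(kn)/\sqrt n$ for $k$ adaptive submissions, which closes the gap left by Blum and Hardt up to logarithmic factors.

## 1. Introduction

### The problem

For every $z$, let $f(\cdot;z):\mathbb R^d\to\mathbb R$ be $G$-Lipschitz with $L$-Lipschitz gradient. Let $F=\mathbb E_{z\sim P}f(\cdot;z)$, and suppose $F(x_0)-\inf F\le\Delta$. Given $n$ independent samples from $P$, we seek an *$\alpha$-stationary point*, meaning $\|\nabla F(x)\|\le\alpha$.

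An algorithm is $(\varepsilon,\delta)$-differentially private (DP) if replacing one sample raises the probability of any output event from $p$ to at most $e^\varepsilon p+\delta$. Throughout, $\varepsilon\le1$ and
$$\rho=\sqrt d/(\varepsilon n).$$
The notation $\tilde O$ hides polylogarithmic factors in all parameters. The letters $c,C$ denote positive absolute constants.

### Best previous results

For $G=L=\Delta=1$, the known bounds on $\alpha$ are as follows.

| Setting | Bound | Source |
|---|---|---|
| Private, population loss | $\tilde O(n^{-1/3}+\rho^{1/2})$ | Arora et al. [2] |
| Private, empirical loss | $\tilde O(\rho^{2/3})$ | [2]; Tran and Cutkosky [18] |
| Nonprivate, population loss | $\tilde O(\min\{n^{-1/3},\sqrt{d/n}\})$ | SPIDER [9]; uniform convergence |
| Lower bound, from convex losses | $\tilde\Omega(n^{-1/2}+\rho)$ | [2] |

Transferring the empirical rate to the population by uniform convergence costs an additive $\sqrt{d/n}$. Zhou et al. [20] used the generalization property of privacy to obtain $\tilde O(d^{1/4}/\sqrt n)$ at constant $\varepsilon$.

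Lowy, Ullman and Wright [15] call the sample complexity of private stationarity a fundamental open problem. They improve the private rates for $d<\varepsilon n$ by an exponential-time warm start, assuming a minimizer lies in a known bounded set. Their population bound is optimal when $d$ and $\varepsilon$ are constant.

### New results

**Theorem 1 (upper bound).** Let $0<\alpha\le G$ and $\beta,\delta\in(0,1/2]$. There is an $(\varepsilon,\delta)$-DP algorithm that returns an $\alpha$-stationary point of $F$ with probability at least $1-\beta$, using
$$n=\tilde O\left(\frac{G^2}{\alpha^2}+\frac{\sqrt d}{\varepsilon}\Big(\frac G\alpha+\frac{\sqrt{GL\Delta}}{\alpha^{3/2}}\Big)\right)$$
samples. It evaluates gradients at $O(1+L\Delta/\alpha^2)$ points, and the whole list of these points is $(\varepsilon,\delta)$-DP.

For $G=L=\Delta=1$ the rate is $\tilde O(n^{-1/2}+\rho^{2/3})$. Up to logarithms, this is optimal among all algorithms when $d\le\varepsilon^2\sqrt n$. Taking $\varepsilon=1$ improves the nonprivate bound throughout $1\ll d\ll n$.

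A *gradient method with $Q$ queries* adaptively chooses at most $Q$ points, the last being its output. At each point it receives the values and gradients of all $n$ sample losses, and it may process them arbitrarily. It is *trajectory-private* if the list of points is $(\varepsilon,\delta)$-DP. This class contains DP-SGD, the nonconvex methods of [2, 18], and the algorithm of Theorem 1.

**Theorem 2 (lower bound).** There is $c>0$ such that the following holds. Let $G=L=\Delta=1$, $\alpha\le c$, $\delta\le1/n$, and
$$\ln(Q/\alpha)\le c\min\{d,\ \varepsilon\sqrt{d/\alpha}\}.\tag{1}$$
If a trajectory-private gradient method with $Q$ queries finds an $\alpha$-stationary point with probability at least $2/3$ on every instance, then
$$n=\Omega\Big(\frac1{\alpha^2}+\frac{\sqrt d}{\varepsilon\alpha^{3/2}}\Big).$$

Under (1), the two theorems determine the sample complexity of this class up to logarithms. They do not determine it in high dimension for algorithms that hide their iterates or make exponentially many queries. That question remains open.

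In the *leaderboard problem* [4], an analyst adaptively submits losses $q_1,\dots,q_k$ with values in $[0,1]$. After round $t$, the mechanism must estimate $\min_{s\le t}\mathbb E_Pq_s$ from its $n$ samples.

Blum and Hardt [4] proved the upper bound $O((\log(kn)/n)^{1/3})$ and the lower bound $\Omega(\sqrt{\log k/n})$ on the error. Hardt [12] reached $\tilde O(n^{-2/5})$ with randomization, and the recent bound of Allouah and Duchi [1] has the same exponent. The theorem of Gribelyuk et al. [11] gives $\tilde O(n^{-1/2}+\sqrt k/n)$, which is near-optimal only for $k\lesssim n$.

**Theorem 3 (leaderboard).** For $\alpha,\beta\in(0,1/2]$, there is a deterministic leaderboard whose $k$ estimates all have error at most $\alpha$ with probability at least $1-\beta$, using
$$n=O\big(\alpha^{-2}\log^3(1/\alpha)\,\log(k/\alpha\beta)\big).$$

### Ideas and credit

LASG, by Chen, Sun and Yin [6], reuses a stale quantity until an innovation test fires, and accounts for staleness with a Lyapunov function. It measures gradient innovation at two points on the *same sample*, so that sampling noise cancels.

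Our method resembles LASG in two places. Blocks of data act as workers that communicate only when their estimates disagree. Gradients are then assembled from stale same-sample differences, which are refreshed only after the iterate has travelled far enough.

The chain of reweighted blocks in Section 2 is, up to the choice of potential, the hierarchy of Gribelyuk et al. [11]. They used it to answer $K$ adaptive statistical queries with $\tilde O(\sqrt K/\alpha+\alpha^{-2})$ samples. I claim no novelty for that architecture. We need a version with a prescribed privacy level and a deterministic version, and prove both in full. Other borrowed tools are credited where they are used.

## 2. The lazy chain

Write $Pq$ for a population mean and $Sq$ for the mean over a sample $S$. Let
$$\psi(x)=\begin{cases}x^2/2,&|x|\le1,\\ |x|-1/2,&|x|>1.\end{cases}$$
Its derivative takes values in $[-1,1]$ and is 1-Lipschitz.

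Fix $J\ge1$ and $\tau>0$, and put $\eta=\tau/3$. Split the data into blocks $S_0,\dots,S_J$ of size $m$. Block $i$ keeps a function $g_i$ on the sample space, initially zero. Its estimate for a query $q$ with values in $[-1,1]$ is
$$y_i(q)=S_i\big[(1+\psi'(g_i))\,q\big].$$

To *reconcile* $q$, scan the $2J$ tests $(j,s)$ with $1\le j\le J$ and $s=\pm1$. Test $(j,s)$ examines the *discrepancy* $s(y_{j-1}(q)-y_j(q))$ and may fire, according to a rule specified later. If it fires, set
$$g_{j-1}\leftarrow g_{j-1}-2\eta sq,\qquad g_j\leftarrow g_j+\eta sq,$$
and restart the scan. The query is reconciled when a full scan passes without firing. The functions $g_i$ persist between queries.

Let $N_j$ count all firings of the tests $(j,\pm1)$, and set $N_0=N_{J+1}=0$. The chain *aborts* immediately after an update that makes
$$W:=\sum_j2^jN_j\ge2^J.$$
After an abort, all answers are zero.

The following facts hold for every firing rule.

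- Always $W<2^{J+1}$. Hence $N_i+N_{i+1}\le2^{J+1-i}$ and
$$|g_i|\le\eta(N_i+2N_{i+1})\le\eta2^{-i}W\le\tau2^{J-i}.\tag{2}$$
- Processing $K$ queries takes at most $2J(K+2^J)$ tests.
- If there is no abort, then $N_J=0$, so $y_J(q)=S_Jq$ throughout.

Define
$$D(g,S)=(P-S)g-S\psi(g).$$

**Lemma 4 (Lyapunov inequality).** If every test that fires has discrepancy at least $\tau$, then at all times
$$\frac{\tau^2}{6}W\le\sum_{i=0}^J2^iD(g_i,S_i).$$

*Proof.* Let $V=-\sum_i2^iD(g_i,S_i)$, which is initially zero. By smoothness of $\psi$, adding $rq$ to $g_i$ increases $-D(g_i,S_i)$ by at most $r(y_i(q)-Pq)+r^2/2$.

When $(j,s)$ fires, the two terms containing the unknown $Pq$ cancel. So $V$ changes by at most
$$2^j\big[-\eta s(y_{j-1}(q)-y_j(q))+\tfrac32\eta^2\big]\le-2^j\tau^2/6.$$
Sum over the firings. ∎

## 3. Private answers to adaptive queries

The first lemma shows that privacy controls $D$ at order $\varepsilon^2$. Its proof uses the monitor argument of Bassily et al. [3].

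**Lemma 5.** Let $\varepsilon\le1/4$. Suppose an $(\varepsilon,\delta)$-DP algorithm maps $S\sim P^m$ to a function $g$ with $|g|\le b$. For every integer $M\ge1$, with probability at least $1-1/M$,
$$D(g,S)\le16\varepsilon^2+4Mb\delta+\frac{12b\ln(M+1)}{\varepsilon m}.$$

*Proof.* Run the algorithm on independent samples $S^1,\dots,S^M$. Call the outputs $g^t$ and put $D_t=D(g^t,S^t)$. Add a dummy $g^0=0$ with $D_0=0$.

Select $t^*$ with probability proportional to $\exp(\varepsilon mD_t/6b)$, and let $g^*,S^*$ be the selected pair. Given the functions $g^t$, each score has sensitivity at most $3b/m$. So this is the $\varepsilon$-DP exponential mechanism, and $(t^*,g^*)$ is $(2\varepsilon,\delta)$-DP. The usual entropy bound for this mechanism gives
$$\mathbb E\max_tD_t\le\mathbb ED_{t^*}+\frac{6b\ln(M+1)}{\varepsilon m}.$$

Apply privacy to the $[0,b]$-valued functions $\mathbf 1[t^*=t]\,g^t_\pm$, exchanging one point of $S^t$ with a fresh draw from $P$. Average over that point and sum over $t$. This gives
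$$\mathbb EPg^*_+\le e^{2\varepsilon}\,\mathbb ES^*g^*_++Mb\delta,\qquad \mathbb EPg^*_-\ge e^{-2\varepsilon}\,\mathbb ES^*g^*_--Mb\delta.$$
Since $4\varepsilon\le1$, we have $4\varepsilon|x|-\psi(x)\le8\varepsilon^2$ for all $x$. Therefore
$$\mathbb ED_{t^*}\le\mathbb ES^*\big[4\varepsilon|g^*|-\psi(g^*)\big]+2Mb\delta\le8\varepsilon^2+2Mb\delta.$$

Thus the nonnegative variable $\max_tD_t$ has mean at most half the claimed bound. If one run exceeded that bound with probability more than $1/M$, the maximum would exceed it with probability at least $1-1/e>1/2$. This contradicts Markov's inequality. ∎

**Proposition 6.** Let $\alpha,\beta,\delta\in(0,1/2]$. There is an $(\varepsilon,\delta)$-DP mechanism for $K$ adaptive queries with values in $[-1,1]$ such that, with probability at least $1-\beta$, every answer is within $\alpha$ of the population mean. It uses
$$\tilde O\big(\alpha^{-2}+\sqrt K/(\alpha\varepsilon)\big)$$
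samples.

*Proof.* Let $\ell=C\ln(K/\alpha\beta\delta)$ with $C$ sufficiently large. Set
$$\tau=\frac\alpha\ell,\qquad \gamma=\frac\varepsilon\ell,\qquad \sigma=\frac\tau\ell,$$
$$J=\max\Big\{1,\Big\lceil\log_2\frac{\varepsilon^2}{\tau^2}\Big\rceil\Big\},\qquad m=\Big\lceil\frac{40\ell^2\sqrt{2^J+K}}{\tau\gamma}\Big\rceil.$$
Then $\varepsilon^2/\tau^2\le2^J\le2+2\varepsilon^2/\tau^2$ and $\ell>6(J+1)$. The total sample size $(J+1)m$ is as claimed.

Run the lazy chain with the following rule. A test with discrepancy $x$ fires with probability $e^a/(1+e^a)$, where $a=(x-2\tau)/\sigma$. After reconciling $q$, release $y_0(q)+N(0,\sigma^2)$.

**Privacy.** Put $\varepsilon_i=\gamma2^{-i/2}$. We show that the transcript, including all test outcomes, is $(\varepsilon_i,e^{-\ell})$-DP with respect to block $i$. As in the sparse vector and target-charging techniques [7], only tests that fire are charged.

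Fix the analyst's coins and two datasets differing in one point of $S_i$. The past transcript determines the current query and all the functions $g_j$. Given that transcript, $y_i(q)$ differs between the datasets by at most $4/m$. Put
$$h=\frac4{m\sigma},\qquad \lambda=\frac{2\ell}{\varepsilon_i}\ge1,\qquad \omega=5\lambda^2h^2.$$
The choice of $m$ gives $h\sqrt{2^J+K}\le\gamma/(10\ell)$. Hence $\lambda h\le1/5$ and $\omega\le\lambda h$.

Consider a test that reads $S_i$. Its log-odds under the two datasets are $a$ and $a+u$, with $|u|\le h$. Let $X\in\{0,1\}$ be its outcome under the first dataset, and let $p=\mathbb EX$. Its log-likelihood ratio is
$$Z=-uX+\ln\big(1+p(e^u-1)\big).$$
Using $\ln(1+p(e^v-1))\le p(v+v^2)$ for $|v|\le1$, we get
$$\ln\mathbb Ee^{\lambda Z-\omega X}\le p\big[\lambda u^2-\omega+(\lambda u+\omega)^2\big]\le0.$$
A Gaussian release has $\mathbb Ee^{\lambda Z}\le e^{\lambda^2h^2}$ when $i=0$. Steps that do not read $S_i$ have $Z=0$.

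At most $2^{J+1-i}$ tests reading $S_i$ fire. Multiplying the conditional bounds shows that the total log-likelihood ratio satisfies
$$\mathbb Ee^{\lambda Z_{\rm tot}}\le\exp\big(10\lambda^2h^22^{-i}(2^J+K)\big)\le e^{0.4}.$$
Hence $\Pr[Z_{\rm tot}>\varepsilon_i]\le e^{0.4-2\ell}\le e^{-\ell}$. This proves the claim for block $i$. In particular, the mechanism is $(\varepsilon,\delta)$-DP.

**Accuracy.** Let $g$ be any function determined by the transcript, with $|g|\le b=\tau2^{J-i}$. Apply Lemma 5 to block $i$ with $M=\lfloor e^{\ell/2}\rfloor$. Since $\varepsilon_im\ge40\ell^2/\tau$, its three terms are at most
$$16\tau b/\ell^2,\qquad 4be^{-\ell/2},\qquad 0.3\,\tau b/\ell.$$
So, except with probability $1/M$,
$$D(g,S_i)\le\tau^22^{J-i}/\ell.\tag{3}$$
We use (3) for the final $g_i$ of every block, as permitted by (2). We also use it for the $2K$ functions $\pm\tau q_t$ on block $J$.

A test with discrepancy below $\tau$ fires with probability at most $e^{-\ell}$. A test with discrepancy above $3\tau$ stays silent with probability at most $e^{-\ell}$.

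For large $C$, a union bound shows that the following hold together with probability at least $1-\beta$: neither kind of test error occurs, all the chosen instances of (3) hold, and every Gaussian noise has magnitude at most $\tau$.

On this event, Lemma 4 gives $W\le6(J+1)2^J/\ell<2^J$. So the chain does not abort. Inequality (3) for $\pm\tau q_t$ gives
$$|S_Jq_t-Pq_t|\le\tau/2+\tau/\ell\le\tau.$$
After reconciliation, $|y_0(q_t)-S_Jq_t|\le3J\tau$. Every answer therefore has error at most $(3J+2)\tau\le\alpha$. ∎

## 4. Proof of Theorem 1

**Vector queries.** We use Kashin's representation theorem [14, 16]. There is an absolute constant $\kappa\ge1$ such that, for every $d$, some $d\times2d$ matrix $U$ with orthonormal rows has the following property: every $v\in\mathbb R^d$ can be written as $v=Ua(v)$ with
$$\|a(v)\|_\infty\le\kappa\|v\|/\sqrt{2d}.$$
Take $a(v)$ to be the admissible vector of least Euclidean norm.

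Following Feldman, Guzmán and Vempala [10], suppose $\|\phi(z)\|\le r$ for all $z$. Ask the $2d$ coordinates of $\sqrt{2d}\,a(\phi(z))/(\kappa r)$ as scalar queries. Rescale the answers and multiply by $U$. Scalar accuracy $\alpha'$ then gives an estimate of $P\phi$ with Euclidean error at most $\kappa r\alpha'$.

**Lazy gradients.** Put
$$s=\frac{\alpha}{2L},\qquad T=\Big\lfloor\frac{8L\Delta}{\alpha^2}\Big\rfloor+1,\qquad R=\Big\lceil\log_2\frac{2G}\alpha\Big\rceil.$$
Every step will have length $s$. At iteration $t$, level $j\in\{0,\dots,R\}$ has the stale anchor
$$a_j=x_{2^j\lfloor t/2^j\rfloor}.$$
This anchor is refreshed whenever the iterate has travelled a further distance $2^js$. A dyadic arrangement of gradient differences also appears in [2], with fresh samples at each node. Here each level reuses its samples.

Define
$$\phi_j(z)=\nabla f(a_j;z)-\nabla f(a_{j+1};z)\quad(j<R),\qquad \phi_R(z)=\nabla f(a_R;z).$$
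Then $\sum_jP\phi_j=\nabla F(x_t)$. Moreover,
$$\|\phi_j(z)\|\le r_j:=2^{j-1}\alpha.$$
For $j<R$, this holds because both gradients use the same sample and $\|a_j-a_{j+1}\|\le2^js$. For $j=R$, it holds because $G\le r_R$.

Give each level its own data and its own copy of Proposition 6, with failure probability $\beta/(R+1)$ and
$$K_j=2d\lceil T/2^j\rceil,\qquad \alpha_j=\frac{2^{-j}}{2\kappa(R+1)}.$$

For $t=0,\dots,T-1$, do the following.

1. For each $j$ such that $2^j$ divides $t$, request a new estimate of $P\phi_j$. The other $\phi_j$ have not changed, so keep their old estimates.
2. Let $v_t$ be the sum of the $R+1$ estimates.
3. If $\|v_t\|\le3\alpha/4$, output $x_t$ and stop. Otherwise set $x_{t+1}=x_t-s\,v_t/\|v_t\|$.

If the loop finishes, output $x_0$.

**Analysis.** From the viewpoint of one copy of Proposition 6, the rest of the algorithm is an adaptive analyst. Each sample belongs to one copy, so the trajectory is $(\varepsilon,\delta)$-DP.

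With probability at least $1-\beta$, every iteration satisfies
$$\|v_t-\nabla F(x_t)\|\le\sum_j\kappa r_j\alpha_j=\alpha/4.$$
On this event, a point output in step 3 is $\alpha$-stationary. Each move decreases $F$ by at least
$$s\alpha/2-Ls^2/2=\alpha^2/(8L).$$
Since $T$ moves would decrease $F$ by more than $\Delta$, the algorithm stops in step 3.

Level $j$ uses
$$\tilde O\Big(4^j+\frac{\sqrt d}\varepsilon\big(\sqrt{2^jT}+2^j\big)\Big)$$
samples. Summing over $j$ and using $2^R<4G/\alpha$ proves the theorem. ∎

**Remark (warm start).** Suppose $G,L=O(1)$ and a minimizer lies in a known ball of radius $O(1)$. As in [15], use half the data for the exponential mechanism on a $1/n$-net of that ball. By Hoeffding's inequality, the selected point has population gap $\tilde O(\zeta)$, where $\zeta=\sqrt{d/n}+d/(\varepsilon n)$. Theorem 1 then gives the rate $\tilde O(n^{-1/2}+\zeta^{1/3}\rho^{2/3})$. This is the optimal $\tilde O(n^{-1/2})$ whenever $d\le(\varepsilon^2n)^{2/3}$.

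## 5. Proof of Theorem 2

For the first term, let $f(x;z)=(\psi(x^{(1)})-zx^{(1)})/2$, where $x^{(1)}$ is the first coordinate and $z\in\{\pm1\}$ has mean $\pm4\alpha$. An $\alpha$-stationary point reveals the sign of the mean. This requires $\Omega(\alpha^{-2})$ samples.

For the second term, we build a valley that passes through about $1/\alpha$ hidden locations, called *keys*. Each key can be found only after the previous one, and only from a weak noisy signal. The keys reuse the same coordinates, so each poses an estimation problem in dimension $\Theta(d)$.

Hidden paths are classical in query lower bounds [13, 19]. The final step is a tracing argument in the style of [5, 8]. Menart and Nikolov [17] study a related private-oracle model for convex optimization.

### 5.1 The landscape

Let $p=\lfloor(d-1)/2\rfloor$. Write $x=(t,y^0,y^1)\in\mathbb R\times\mathbb R^p\times\mathbb R^p$, ignoring any remaining coordinate. Put $Y_j=y^{j\bmod2}$. Call keys $u_1,\dots,u_T\in\mathbb R^p$ *regular* if all their norms lie in $[0.9,1.1]$.

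Fix the following smooth functions, with first two derivatives bounded by absolute constants.

- $\theta$ equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$, with $\theta'<0$ in between.
- $a(s)=1-\theta(5s-2)$.
- $b$ takes values in $[0,1]$, is supported in $[0.1,0.9]$, and equals $1$ on $[0.3,0.7]$.
- $\pi$ is nondecreasing, vanishes on $[0,2]$, and has derivative $1$ on $[3,\infty)$.
- $H$ is nondecreasing, equals $t+1$ for $t\le T$, and is constant for $t\ge T+1$.

Put $k_0=w_0=1$. For $j\ge1$, put
$$k_j=\theta(10\|Y_j-u_j\|-1),\qquad w_j=\theta(10\|Y_j-u_j\|-2).$$
Note that $k_j>0$ implies $w_j=1$. Define
$$\varphi(Y,u)=\theta(\|Y\|-3)\big(\|Y\|^2-2\langle Y,u\rangle-30\big).$$
This is nonpositive when $\|u\|\le1.1$.

For $t=j+s$ with $j\in\{0,\dots,T-1\}$ and $s\in[0,1]$, let
$$\chi=(1-a(s))k_j+a(s)k_{j+1},$$
$$\Gamma=b(s)\big[w_j\,\varphi(Y_{j+1},u_{j+1})+w_{j+1}\,\varphi(Y_j,u_j)\big].$$
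The first term in the bracket is the *forward guide*. The second term is omitted when $j=0$. For $t\le0$, set $(\chi,\Gamma)=(1,0)$. For $t\ge T$, set $(\chi,\Gamma)=(k_T,0)$. These definitions join smoothly.

Finally, let
$$\Phi=t-2H(t)\chi+c_0\Gamma+\pi(\|y^0\|)+\pi(\|y^1\|),$$
where the absolute constant $c_0>0$ is chosen so that $c_0|\partial_t\Gamma|\le1/4$ for regular keys.

For regular keys, $\|\nabla\Phi\|$, $\|\nabla^2\Phi\|$ and $\Phi(0)-\inf\Phi$ are all $O(T)$, with constants independent of $p$. Indeed, only $O(1)$ terms are active at any point, and every radial function is constant near its center.

**Lemma 7.** There is an absolute $c_1>0$ such that, for regular keys, $\|\nabla\Phi(x)\|<c_1$ implies $\|Y_T-u_T\|<0.2$.

*Proof.* If $t\le0$, then $\partial_t\Phi=-1$. If $t\ge T$ and $k_T=0$, then $\partial_t\Phi=1$. It remains to exclude small gradients at $t=j+s\in[0,T]$.

For $l\in\{j,j+1\}$ with $l\ge1$ and $Y_l\ne u_l$, let $\partial_l$ be the derivative in $Y_l$ along the unit vector pointing away from $u_l$. Every term of $\Phi$ has $\partial_l\ge0$, for these reasons:

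- The functions $k_l$ and $w_l$ decrease in this direction and have nonpositive coefficients.
- The gradient of $\varphi(Y_l,u_l)$ is $2\theta(\|Y_l\|-3)(Y_l-u_l)$ plus a nonnegative multiple of $Y_l$. The latter occurs only when $\|Y_l\|\ge3$.
- The gradient of $\pi(\|Y_l\|)$ is a nonnegative multiple of $Y_l$, and occurs only when $\|Y_l\|\ge2$.
- When $\|Y_l\|\ge2$, we have $\langle Y_l,Y_l-u_l\rangle>0$.

Moreover, if $\|Y_l-u_l\|\ge0.1$, then
$$\partial_l\big[c_0\varphi(Y_l,u_l)+\pi(\|Y_l\|)\big]\ge\min\{0.2c_0,\ 0.4\}.\tag{4}$$
To see this, use $\varphi$ when $\|Y_l\|\le3$ and $\pi$ otherwise.

*Case $b(s)=1$.* Here $b'(s)=0$. If $k_j=k_{j+1}=0$, then $\partial_t\Phi=1$.

Otherwise one of the two indices has $w=1$. By (4), a small gradient forces the other index to have $k=w=1$. Applying (4) again forces $k=1$ for the first index. For index $0$ these equalities hold by definition. Thus $k_j=k_{j+1}=1$ and $\partial_t\Phi=-1$, so the gradient is not small.

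*Case $b(s)<1$.* Here $a$ is locally equal to $0$ or $1$, so $\chi=k_l$ for one index $l$. If $k_l\notin[1/4,3/4]$, then
$$|\partial_t\Phi|\ge|1-2k_l|-1/4\ge1/4.$$
Otherwise $l\ge1$. Since $H(t)\ge1$,
$$\partial_l\Phi\ge20\min\{|\theta'(r)|:\theta(r)\in[1/4,3/4]\}>0.\qquad∎$$

### 5.2 The samples

Let $\mu=C_1\alpha$ for a large constant $C_1$, and let $T=\lceil1/\mu\rceil$. The constant $c$ in the theorem is chosen last and sufficiently small.

Draw independent keys $u_j\sim N(0,I/p)$. By Gaussian concentration and (1), they are regular except with probability at most $1/p$. Sample $i$ consists of the vectors
$$z_{ij}=\mu u_j+\xi_{ij},\qquad j=1,\dots,T,$$
where the $\xi_{ij}\sim N(0,I/p)$ are independent. Let $\tilde z_{ij}$ be the projection of $z_{ij}$ onto the ball of radius $3$.

The $i$th loss is $\mu\Phi/C_0$, with one change: in each forward guide, replace $\varphi(Y_{j+1},u_{j+1})$ by $\varphi(Y_{j+1},\tilde z_{i,j+1}/\mu)$. For regular keys and a suitable absolute $C_0$, this is an instance with $G=L=\Delta=1$ and $x_0=0$.

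The function $\varphi$ is affine in its second argument. Gaussian concentration gives
$$\|\mathbb E[\tilde z_{ij}\mid u_j]-\mu u_j\|\le\mathbb E(\|\xi_{ij}\|-2)_+\le e^{-p/2}.$$
Thus $\|C_0\nabla F-\mu\nabla\Phi\|=O(e^{-p/2})$ everywhere. By (1) and the choice of $C_1$, Lemma 7 applies at every $\alpha$-stationary point of $F$.

### 5.3 The keys are found in order

Say that a query *touches key $j$* if $\|Y_j-u_j\|\le0.3$. For regular keys, a successful run touches key $T$.

Define *simulation $j$* by running the algorithm with the same coins, but with $k_l=w_l=0$ for all $l\ge j$ in the losses. Extend the algorithm arbitrarily to any responses on which it is undefined. Simulation $j$ depends only on the coins, the keys $u_l$ with $l<j$, and the vectors $z_{il}$ with $l\le j$. Its queries agree with the real run up to and including the first query that touches a key $l\ge j$.

Let $\mathcal B$ be the event that, for some $j$, simulation $j$ touches a key $l>j$. Such a key is independent of that simulation. A fixed ball of radius $0.3$ has $N(0,I/p)$-measure at most $e^{-p/2}$. By (1),
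$$\Pr(\mathcal B)\le T^2Qe^{-p/2}\le1/p.$$

Let $v_j$ be the value of $Y_j$ at the first real query that touches key $j$. Set $v_j=0$ if there is no such query or the keys are not regular. Always $\|v_j\|\le1.4$. If $v_j\ne0$, then $\langle v_j,u_j\rangle\ge1/2$.

Outside $\mathcal B$, the first real query touching any key $l\ge j$ belongs to simulation $j$, and it touches key $j$. Hence, outside $\mathcal B$, each nonzero $v_j$ comes from a query of simulation $j$. Also, a successful run with regular keys has every $v_j\ne0$. It follows that
$$\Pr[v_j\ne0]\ge1/2,\qquad \mathbb E\langle v_j,u_j\rangle\ge1/4.$$

### 5.4 Tracing

We may assume $n\le\sqrt d/(\varepsilon\alpha^{3/2})$. Put
$$\zeta_j=\sum_i\xi_{ij}-u_j/\mu.$$
This Gaussian vector has covariance $(n+\mu^{-2})I/p$. Its covariance with each $z_{ij}$ is $I/p-I/p=0$. It is therefore independent of simulation $j$.

Outside $\mathcal B$, bound $-\langle v_j,\zeta_j\rangle$ by the maximum of $-\langle v,\zeta_j\rangle$ over $v=0$ and those values of $Y_j$ in simulation $j$ that have norm at most $1.4$. Conditionally on the simulation, this is a maximum of at most $Q+1$ centered Gaussians. On $\mathcal B$, use Cauchy–Schwarz. Together these give
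$$\mathbb E\Big\langle v_j,\sum_i\xi_{ij}\Big\rangle\ge\frac1{4\mu}-C\sqrt{\frac{(n+\mu^{-2})\ln(2Q)}p}\ge\frac1{8\mu}.\tag{5}$$
The last step uses $n\mu^2=O(\sqrt{d\alpha}/\varepsilon)$ and (1).

Now fix regular keys. The tuple $(v_j)_j$ is a function of the trajectory, so it is $(\varepsilon,\delta)$-DP. Let $(v'_j)_j$ be the tuple obtained when sample $i$ is replaced by an independent copy. Define
$$A=\sum_j\langle v_j,\xi_{ij}\rangle,\qquad A'=\sum_j\langle v'_j,\xi_{ij}\rangle.$$
Since $(v'_j)_j$ is independent of $(\xi_{ij})_j$, we have $\mathbb EA'=0$ and $\mathbb E|A'|\le\sqrt{2T/p}$.

Both $|A|$ and $|A'|$ are at most $1.4\sum_j\|\xi_{ij}\|$, whose mean is at most $1.4T$. Condition on the two datasets and apply privacy to the positive and negative parts. This gives
$$\mathbb EA\le e^\varepsilon\mathbb EA'_+-e^{-\varepsilon}\mathbb EA'_-+3\delta T\le2\varepsilon\sqrt{T/p}+3\delta T.$$
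For irregular keys, $A=0$.

Sum over $i$, use $n\delta\le1$, and compare with (5) summed over $j$:
$$\frac{T}{8\mu}\le2n\varepsilon\sqrt{T/p}+3T.$$
For $\mu\le1/48$, this yields
$$n\ge\frac{\sqrt{Tp}}{32\varepsilon\mu}=\Omega\Big(\frac{\sqrt d}{\varepsilon\alpha^{3/2}}\Big).\qquad∎$$

## 6. Proof of Theorem 3

Set
$$J=\lceil\log_2(2/\alpha)\rceil,\qquad \tau=\frac{\alpha}{2(J+1)},\qquad Q_0=3J(k+2^J),$$
$$\ell=\ln\frac{4(J+1)Q_0}\beta,\qquad m=\lceil80\ell/\tau^2\rceil.$$
The sample size $(J+1)m$ is as claimed.

Run the lazy chain, firing a test exactly when its discrepancy exceeds $\tau$. Keep a score $r$, initially $1$. After reconciling $q_t$, repeat the following *ladder test* until it does not fire: if $y_0(q_t)<r-\alpha/2$, decrease $r$ by $\alpha/2$. Then publish $r$.

Since $y_0(q_t)\ge0$, at most $2/\alpha\le2^J$ ladder tests fire. The run contains at most $Q_0$ tests of both kinds. By (2), always $|g_i|\le\tau2^J\le1$.

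**A fixed function.** Let $|g|\le1$ and $X=g+g^2/2$. Then $X^2\le\frac94g^2$, so
$$Pe^{-X/5}\le1-\frac{PX}5+\frac{P(X^2)}{25}\le e^{-Pg/5}.$$
If $g$ is independent of $S_i$, Markov's inequality gives
$$\Pr[D(g,S_i)>5u/m]\le e^{-u}.\tag{6}$$

**Counting runs.** We adapt the compression argument of [4]. Fix the analyst's coins and all blocks except $S_i$. Number the tests in order of execution. Let $E$ be the set of indices of tests that read $S_i$ and fire.

Given $E$, the run can be replayed without seeing $S_i$. Thus each candidate set $E\subseteq[Q_0]$ determines a final function $g_i^E$ that is independent of $S_i$ and satisfies $|g_i^E|\le1$. The empty set gives $g_i^E=0$.

There are at most $Q_0^M$ candidates of size $M\ge1$. Apply (6) with $u=M\ell$, and take a union bound over $E$ and $i$. Except with probability $\beta/2$, every block ends with
$$D(g_i,S_i)\le\frac{5\ell}m\big(N_i+N_{i+1}+2^J\mathbf 1[i=0]\big).$$
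Lemma 4 now gives
$$\frac{\tau^2}6W\le\frac{5\ell}m\Big(\frac32W+2^J\Big).$$
An abort means $W\ge2^J$, which would imply $m\le75\ell/\tau^2$. So on this event there is no abort.

**Accuracy.** Without an abort, no test reading $S_J$ fires. The run is then the replay for block $J$ with $E=\varnothing$. The queries of that replay are independent of $S_J$. By Hoeffding's inequality, they all satisfy $|S_Jq_t-Pq_t|\le\tau$, except with probability $2ke^{-2m\tau^2}\le\beta/2$.

With probability at least $1-\beta$, every reconciliation therefore ends with
$$|y_0(q_t)-Pq_t|\le(J+1)\tau=\alpha/2.$$

At the end of round $s$, we have $r\le y_0(q_s)+\alpha/2\le Pq_s+\alpha$, and $r$ never increases. Conversely, either $r=1$, or its last decrease, in some round $s$, left $r>y_0(q_s)\ge Pq_s-\alpha/2$. So the score published in round $t$ is within $\alpha$ of $\min_{s\le t}Pq_s$. ∎
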